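\documentclass[a4paper,10pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}
\title{On the ergodicity of the L\'evy transformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we prove that the L\'evy transformation $B\mapsto\int\sgn(B)\,dB$ of Wiener space is exact. In particular it is ergodic. This answers a question of Revuz and Yor and proves a conjecture of Dubins, \'Emery and Yor on continuous martingales. The proof combines a coupling made of synchronous and mirror stages with a counting argument for the last zeros of the iterates. We also show that correlations of Lipschitz functionals decay polynomially, and in general no faster.
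\end{abstract}

\maketitle

\section{Introduction and Notation}
The subject of this article is the L\'evy transformation, which sends a standard Brownian motion (BM) $B$ with local time $L$ at zero to the BM
\begin{equation}\label{levy}
(TB)_t=\int_0^t\sgn(B_s)\,dB_s=|B_t|-L_t .
\end{equation}
It preserves Wiener measure and erases the signs of the excursions of $B$. Whether $T$ is ergodic is a long-standing question, recorded by Revuz and Yor in \cite[Chapter VI]{RY}.

Our \textit{first} main result is that the answer is yes. In fact $T$ is exact, and therefore mixing of all orders. Our \textit{second} main result is quantitative: for Lipschitz functionals of the path on $[0,1]$, the correlations after $n$ iterations are at most $Cn^{-\kappa}$ for some $\kappa>0$. No uniform bound of order $o(1/n)$ holds. Both results are contained in Theorem \ref{main}.

Several partial results were known. Dubins and Smorodinsky \cite{DS} proved that a modified version of $T$ for the simple random walk is Bernoulli. Dubins, \'Emery and Yor \cite{DEY} showed that the ergodicity of $T$ is equivalent to a conjecture on continuous martingales, which is Corollary \ref{ocone} below. Malric proved that the zeros of the iterates are dense \cite{M1} and that almost every orbit is dense in Wiener space \cite{M2}; see also Brossard and Leuridan \cite{BL}. The work closest to ours is that of Prokaj \cite{P1,P2}. By reflecting the path at a stopping time, he reduced ergodicity, mixing and exactness to the existence of times near $1$ at which one iterate vanishes while all earlier iterates are far from zero. He left the existence of such times open. As far as we know, neither their existence nor the ergodicity of $T$ has been proved since.

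Our coupling resembles the one in the work of Kolb and W\"ubker \cite{KW} on BM with jump boundary. They move two copies synchronously until the position is symmetric and then mirror them, so that the boundary mechanism merges the copies. Every stage ends at a Brownian exit time, and exponential moments of these times give the rate. Here the boundary mechanism is the folding at zero in \eqref{levy}, and the symmetric positions are the times considered by Prokaj. The new step is to show that there are many symmetric positions. For this we read the sequence of iterates backwards, as in \cite{M2,BL}. It turns out that each record of the last zeros can be located from the next record before its own excursion signs are revealed. These signs are then fair coins, and half of the outcomes produce a symmetric position.

In section 2 we describe the last zeros of the iterates. Section 3 shows that the rate of mixing is at best polynomial. Section 4 establishes the abundance of symmetric positions, and in section 5 we construct the coupling and prove the main theorem. Section 6 contains the application to martingales.

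\subsection{Notation}
Let $(\mathcal F_t)_{t\ge0}$ be the augmented filtration of $B$. For $n\geq0$ put
\[
\beta^n=T^nB,\qquad h_n(t)=\prod_{0\le i<n}\sgn(\beta^i_t),\qquad\text{so that}\qquad \beta^n_t=\int_0^th_n(s)\,dB_s .
\]
Each $\beta^n$ is an $(\mathcal F_t)$-BM, and $T$ commutes with Brownian scaling. We use two classical facts (see \cite[Chapters VI and XII]{RY}).
\begin{itemize}
\item[(L1)] $|\beta^n_t|=\beta^{n+1}_t-\min_{s\le t}\beta^{n+1}_s$. On every interval $[0,t]$ the paths $|\beta^n|$ and $\beta^{n+1}$ determine each other.
\item[(L2)] Given $|\beta^n|$, the signs of the excursions of $\beta^n$ are independent and uniform on $\{-1,1\}$.
\end{itemize}
The transformation $T$ is called \textit{exact} if $\bigcap_n\sigma(\beta^n)$ is trivial. Equivalently, $\EE[F\mid\beta^n]\to\EE F$ in $L^2$ for every square integrable functional $F$ of $B$. We measure the speed by
\[
\Delta(n)=\sup_F\bigl\|\EE[F(B)\mid\beta^n]-\EE F(B)\bigr\|_2 ,
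\]
where $F$ runs over the $1$-Lipschitz functions on $(C[0,1],\|\cdot\|_\infty)$. For such $F$ and all $G\in L^2$ one has $|\mathrm{Cov}(F,G\circ T^n)|\le\Delta(n)\|G\|_2$. The letters $c,C$ denote positive absolute constants, which may change from line to line.

\section{The last zeros of the iterates}
In sections 2--4 all paths are restricted to $[0,1]$. We extend $(\beta^n)_{n\geq0}$ to a stationary sequence $(\beta^n)_{n\in\mathbb Z}$ with $\beta^{n+1}=T\beta^n$ and $\beta^0=B$. We write $\mathcal G_n=\sigma(\beta^n)$, so that $\mathcal G_{n+1}\subset\mathcal G_n$. After removing a null set, every $w=\beta^n$ has the following properties: $w(1)\ne0$; neither $0$ nor $1$ is a point of local extremum; and the values of $|w|$ at different local extrema of $w$ are different and non-zero. Put
\[
u_n=\sup\{t\le1:\beta^n_t=0\},\qquad H_n=\max_{[u_n,1]}|\beta^n| .
\]
Both variables are $\mathcal G_{n+1}$-measurable. By (L1), $u_n$ is the time at which $\beta^{n+1}$ attains its minimum. By \eqref{levy}, for $i<k$,
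\begin{equation}\label{rigid}
\beta^i=\pm\beta^k+\text{const}\qquad\text{on }\Bigl[\max_{i\le l<k}u_l,\,1\Bigr].
\end{equation}

We call $x\in[0,1)$ \textit{extremal} for $w$ if $w(x)$ is the maximum or the minimum of $w$ on $[x,1]$. The opposite extremum on $[x,1]$ is then attained at a unique point $x^+\in(x,1)$, which is again extremal. The points $x^+<x^{++}<\cdots$ are the \textit{successors} of $x$. They tend to $1$, since $w$ is continuous and not constant near $1$. Moreover,
\begin{equation}\label{succ}
\text{if $x\le y$ are extremal, the successors of $y$ are the successors of $x$ that exceed $y$.}
\end{equation}
To see this we may assume that $x\le y<x^+$ and that $w(x^+)$ is a maximum. Then $w(y)<w(x^+)$, so $w(y)$ is the minimum on $[y,1]$, and $y^+=x^+$.

The \textit{turning points} of $w$ are the point at which $w$ attains its minimum on $[0,1]$, together with the successors of that point. They are all local extrema.

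\begin{lemma}\label{turning}
For $i<k$ the time $\max_{i\le l<k}u_l$ is a turning point of $\beta^k$. On every finite interval of indices the sequence $(u_l)$ attains its maximum only once.
\end{lemma}
\begin{proof}
We use downward induction on $i$. For $i=k-1$ the claim is (L1). Suppose that $x=\max_{i\le l<k}u_l$ is a turning point of $\beta^k$ and that $u_{i-1}>x$. The path $\beta^i$ attains its minimum at $u_{i-1}$. By \eqref{rigid}, $\beta^k$ attains there one of its two extrema on $[x,1]$. One of them is attained only at $x$, so $u_{i-1}=x^+$.

If the maximum over an interval of indices were attained at both $i$ and $k>i$, then the zero $u_k$ would be a local extremum of $\beta^k$. This has been excluded.
\end{proof}

Define the \textit{records} by $k_0=0$ and $k_{m}=\min\{k>k_{m-1}:u_k>u_{k_{m-1}}\}$. They are a.s.\ finite. Indeed, $\sup_{k\ge n}u_k$ is stationary and non-increasing in $n$, hence constant in $n$. If it were equal to $u_n$ with positive probability, Poincar\'e recurrence would show that it is attained twice, contrary to Lemma \ref{turning}.

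The time $t_0=u_0$ is extremal for $B$. Let $t_1<t_2<\cdots$ be its successors. These are the turning points of $B$ that exceed $u_0$. This follows from \eqref{succ} if $B$ attains its minimum before $u_0$, and otherwise the minimum is attained at $t_1$. Put
\[
\omega(t)=\max_{[t,1]}B-\min_{[t,1]}B,\qquad R_j=\omega(t_j),\qquad J_m=\#\{j\ge1:t_j\le u_{k_m}\}.
\]
Then $J_0=0$. By \eqref{rigid} and the monotonicity of $\omega$,
\begin{equation}\label{sandwich}
R_{J_m+1}\le H_{k_m}=\omega(u_{k_m})\le R_{J_m}.
\end{equation}

Finally, consider the last excursion of $\beta^n$ before $u_n$ whose absolute height exceeds $H_n$. Let $e_n$ be its sign, and put $e_n=1$ if there is no such excursion. Let $A_n=\{\sgn(\beta^n_1)=-e_n\}$. The excursion is selected by looking only at $|\beta^n|$, so (L2) gives
\begin{equation}\label{coin}
\PP(A_n\mid\mathcal G_{n+1})=\tfrac12 .
\end{equation}
A record $k_m$ with $m\ge1$ is called \textit{protected} if $A_{k_m}$ occurs. We write $U_m$ for the number of protected records among $k_1,\dots,k_m$.

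\begin{lemma}\label{records}
Let $m\ge1$, $k=k_m$ and $k'=k_{m-1}$.
\begin{enumerate}
\item The time $u_{k'}$ is a turning point of $\beta^k$, and exactly $J_m-J_{m-1}$ turning points of $\beta^k$ lie in $(u_{k'},u_k)$.
\item If $k$ is protected, then $H_{k'}>2H_k$, and $|\beta^i_{u_k}|>H_k$ for all $0\le i<k$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $u_{k'}=\max_{0\le l<k}u_l$, so Lemma \ref{turning} applies. By \eqref{rigid}, $u_{k'}$ is also extremal for $B$ and has the same successors for $B$ as for $\beta^k$. By \eqref{succ} these are the $t_j$ that exceed $u_{k'}$. None of them equals the zero $u_k$ of $\beta^k$.

(2) Suppose that no excursion of $\beta^k$ is higher than $H_k$. Then $A_k$ says that $\beta^k_1<0$, so the minimum of $\beta^k$ is attained after $u_k$. This means $u_{k-1}>u_k$, which is impossible for a record. Hence there is a last higher excursion. Let $z$ be the time of its peak.

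We treat the case $\beta^k_1>0$; in the other case exchange maxima and minima. We have $\beta^k_z<-H_k$. On $(z,1]$ we have $\beta^k_z<\beta^k\le H_k$, with equality only after $u_k$. The first turning point after $z$ is an extremum of $\beta^k$ over an interval $[b,1]$ with $b\le z$. It cannot be a minimum, so it is a maximum and lies after $u_k$. Therefore $u_{k'}\le z$.

It follows that $\beta^k$ has oscillation greater than $2H_k$ on $[u_{k'},1]$ and takes every value of $[-H_k,H_k]$ on $(u_{k'},1]$. By \eqref{rigid} the first fact gives $H_{k'}>2H_k$. For $0\le i<k$ we have $\beta^i=\beta^i_{u_k}\pm\beta^k$ on $(u_{k'},1]$, and $\beta^i$ has no zero there. The second fact therefore gives $|\beta^i_{u_k}|>H_k$.
\end{proof}

\section{A limit on the speed of convergence}
By \eqref{rigid}, a short piece of the path survives many iterations up to its sign. This rules out an exponential rate.

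\begin{proposition}\label{slow}
We have $\Delta(n)\ge 10^{-5}/n$ for all $n\ge1$.
\end{proposition}
\begin{proof}
Let $\sqrt\eta=10^{-4}/n$ and $F(w)=\frac12|w(1)-w(1-\eta)|$. This function is $1$-Lipschitz. Its standard deviation is at least $0.3\sqrt\eta$, and $\|F\|_4\le\sqrt\eta$. The arcsine law gives $\PP(u_i>1-\eta)\le\sqrt\eta$. By \eqref{rigid}, $F(B)=F(\beta^n)$ outside an event of probability at most $n\sqrt\eta=10^{-4}$. H\"older's inequality gives $\|F(B)-F(\beta^n)\|_2\le0.2\sqrt\eta$, and so
\[
\bigl\|\EE[F(B)\mid\beta^n]-\EE F\bigr\|_2\ge\|F(\beta^n)-\EE F\|_2-0.2\sqrt\eta\ge0.1\sqrt\eta .\qedhere
\]
\end{proof}

\section{Existence of symmetric positions}
The path at a record is not a BM, so \eqref{coin} cannot be applied to it directly. We get around this by a mass transport argument (for the general principle see \cite[Chapter 8]{LP}). The following estimate is the central step of the paper.

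\begin{proposition}\label{transport}
For all integers $j\ge0$ and all $\varepsilon\in(0,\infty]$,
\[
\EE\sum_{m\ge1}9^{-U_m}\Bigl(\frac{27}{25}\Bigr)^m\mathbf 1\{J_m=j,\ H_{k_m}\le\varepsilon\}\le\frac32\Bigl(\frac52\Bigr)^j\min(\varepsilon,1).
\]
\end{proposition}
\begin{proof}
Let $k\in\mathbb Z$ and $d\ge0$. Let $x<u_k$ be the turning point of $\beta^k$ for which exactly $d$ turning points lie in $(x,u_k)$, and put
\[
\sigma_d(k)=\sup\{i<k:u_i=x\}.
\]
If there is no such $x$ or no such $i$, or if $k=-\infty$, put $\sigma_d(k)=-\infty$. Since $u_i$ is $\mathcal G_{i+1}$-measurable,
\begin{equation}\label{predictable}
\{\sigma_d(k)=i\}\in\mathcal G_{i+1}.
\end{equation}
Let $V_n=1/9$ on $A_n$ and $V_n=1$ otherwise. By \eqref{coin}, $\EE[V_n\mid\mathcal G_{n+1}]=5/9$.

Fix non-negative integers $d_1,\dots,d_m$. Starting from $n_m=k$, define $n_{l-1}=\sigma_{d_l}(n_l)$ for $l=m,\dots,1$. For $i\in\mathbb Z$ put
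\[
Y(k,i)=\mathbf 1\{H_k\le\varepsilon,\ n_0=i\}\prod_{l=1}^mV_{n_l}.
\]
Let $D$ be the event that $H_{k_m}\le\varepsilon$ and $J_l-J_{l-1}=d_l$ for $1\le l\le m$. On $D$, Lemmas \ref{turning} and \ref{records}(1) give $k_{l-1}=\sigma_{d_l}(k_l)$ for these $l$, and hence $Y(k_m,0)=9^{-U_m}$. By stationarity,
\[
\EE\bigl[9^{-U_m};D\bigr]\le\sum_{k\ge1}\EE Y(k,0)=\sum_{k\ge1}\EE Y(0,-k)\le\EE\Bigl[\prod_{l=1}^mV_{n_l};\ H_0\le\varepsilon,\ n_1>-\infty\Bigr],
\]
where now $n_m=0$. Split the last expectation according to the value $i$ of $n_1$. By \eqref{predictable}, the variable $\mathbf 1\{H_0\le\varepsilon,\,n_1=i\}\prod_{l\ge2}V_{n_l}$ is $\mathcal G_{i+1}$-measurable. The factor $V_{n_1}$ can therefore be replaced by $5/9$. We then weaken $n_1>-\infty$ to $n_2>-\infty$ and repeat. The last step uses that $H_0$ is $\mathcal G_1$-measurable. Since $H_0\ge|B_1|$, we obtain
\[
\EE\bigl[9^{-U_m};D\bigr]\le(5/9)^m\,\PP(H_0\le\varepsilon)\le(5/9)^m\min(\varepsilon,1).
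\]
There are $\binom{m+j-1}{j}$ sequences with $d_1+\dots+d_m=j$. The claim follows from $\frac{27}{25}\cdot\frac59=\frac35$ and
\[
\sum_{m\ge1}\binom{m+j-1}{j}\Bigl(\frac35\Bigr)^m=\frac35\Bigl(\frac52\Bigr)^{j+1}.\qedhere
\]
\end{proof}

The proposition is useful because $R_j$ decays like $e^{-j}$, and $e>5/2$. This decay comes from elementary properties of the range of BM (compare \cite{I}). Let $W_r=B_{1-r}-B_1$, continued for $r>1$ by an independent BM. Let $\theta(x)$ be the first time at which the range of $W$ has length $x$.

\begin{lemma}\label{range}
There is a constant $C_1\geq1$ such that, for every integer $p\ge1$, the following hold with probability at least $1-Ce^{-cp}$:
\begin{enumerate}
\item $H_0\le p$, and $4^{-j}\le R_{j+1}\le R_j\le e^{-0.95j}$ for all $j\ge p$;
\item $\sum_{l=0}^{j}4^l\theta(2^{-l})\le C_1j$ for all $j\ge p$.
\end{enumerate}
\end{lemma}
\begin{proof}
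(1) Say that a crossing occurs when $W$, coming from one end of its range, reaches the other end. Suppose that $W$ is at one end of a range of length $x$. By the gambler's ruin formula, the length reaches $y>x$ before the next crossing with probability $x/y$. Apply the strong Markov property at $\theta(x)$ and at the following crossings, and let $x\to0$. This shows that the logarithms of the lengths at the crossings form a Poisson process $\Pi$ of rate $1$ on $\mathbb R$.

For $j\ge0$ there is exactly one crossing between the times $1-t_{j+1}$ and $1-t_j$, and it occurs at length $R_{j+1}<R_j$. Crossings after time $1-t_0$ occur at length at least $R_0$. Hence
\[
\Pi\cap(-\infty,\log R_0)=\{\log R_j:j\ge1\}.
\]
We may assume that $p\le e^{p/100}$. Since $|B_1|\le R_0=H_0\le\max|B|$, we have $e^{-p/100}\le R_0\le p$ outside an event of probability $Ce^{-cp}$. Assume this and let $j\ge p$. If $R_j>e^{-0.95j}$, then $\Pi$ has at least $j$ points in $(-0.95j,0.01j)$. If $R_{j+1}<4^{-j}$, then $\Pi$ has at most $j$ points in $(-j\log4,-0.01j)$. These intervals have length $0.96j$ and more than $1.37j$. Both events thus have probability at most $e^{-cj}$, and we sum over $j$.

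(2) By the strong Markov property, symmetry and scaling, the variables $D_i=4^i(\theta(2^{-i})-\theta(2^{-i-1}))$ are independent and identically distributed. They have an exponential moment, since $D_0$ is at most the exit time of $W$ from $(-1,1)$. The sum in question equals $\sum_{i\geq0}w_iD_i$ with $0\le w_i\le\frac43$ and $\sum_iw_i=\frac43(j+1)$. For small $\delta>0$, Jensen's inequality gives
\[
\EE\exp\Bigl(\delta\sum_iw_iD_i\Bigr)\le\bigl(\EE e^{4\delta D_0/3}\bigr)^{j+1}<\infty .
\]
Apply Markov's inequality with $C_1$ large and sum over $j\ge p$.
\end{proof}

\begin{lemma}\label{many}
For every integer $p\geq1$ there is an event $\Gamma_p$ of probability at least $1-Ce^{-cp}$ on which the statements of Lemma \ref{range} hold, $J_{440p}\ge p$, and
\begin{equation}\label{density}
U_m\ge\frac{m+J_m}{110}\qquad\text{whenever }J_m\ge p .
\end{equation}
\end{lemma}
\begin{proof}
Apply Proposition \ref{transport} with $\varepsilon=e^{-0.95j}$ and note that $\log\frac52<0.92$. By Markov's inequality, the sum appearing there exceeds $e^{-0.02j}$ with probability at most $\frac32e^{-0.01j}$. Let $\Gamma_p$ be the event that this happens for no $j\ge p$ and that the statements of Lemma \ref{range} hold. On $\Gamma_p$, if $J_m=j\ge p$, then $H_{k_m}\le e^{-0.95j}$ by \eqref{sandwich}. Consequently
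\[
U_m\log9\ge m\log\tfrac{27}{25}+0.02j\ge0.02(m+j),
\]
which gives \eqref{density}.

By \eqref{sandwich} and Lemma \ref{records}(2),
\begin{equation}\label{halving}
R_{J_m+1}\le H_{k_m}\le2^{-U_m}H_0 .
\end{equation}
If $J_m$ were eventually constant, Proposition \ref{transport} with $\varepsilon=\infty$ would force $U_m\to\infty$, contrary to \eqref{halving}. So $M=\min\{m:J_m\ge p\}$ is a.s.\ finite. On $\Gamma_p$, \eqref{halving} with $m=M-1$ gives $4^{-p}\le2^{-U_{M-1}}p$. Hence $U_M\le3p+1\le4p$, and \eqref{density} gives $M\le440p$.
\end{proof}

For the rate we also need to know how many iterations these records take.

\begin{lemma}\label{time}
With probability at least $1-Ce^{-cp}$ there is an $m$ with $k_m<2^{886p}$ and $J_m\ge p$.
\end{lemma}
\begin{proof}
Let $n=2^{884p}$. Say that $k\ne i$ is visible from $i$ if $|k-i|\le n$ and $u_k$ is the largest of the $u_l$ with $l$ between $i$ and $k$ inclusive. Arrange $1,\dots,n$ in the binary tree whose root is the index of the largest $u_l$, with the indices to its left and to its right arranged recursively in the same way. This is the Cartesian tree of \cite{V}, and it is well defined by Lemma \ref{turning}. Every ancestor of $i$ is visible from $i$, and fewer than $2^{882p}$ vertices have fewer than $882p$ ancestors. By stationarity,
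\[
\PP(\text{fewer than $882p$ indices are visible from }0)\le2^{882p}/n=4^{-p}.
\]

Suppose that at least $882p$ indices are visible from $0$ and that $\Gamma_{2p}$ occurs. The positive visible indices are records. If there are at least $880p$ of them, then one satisfies $H_i\le R_{2p}$, by Lemma \ref{many} and \eqref{sandwich}. Otherwise at least $2p$ negative indices $i$ are visible. By Lemma \ref{turning} their times $u_i$ are distinct members of $\{t_1,t_2,\dots\}$, and $H_i=\omega(u_i)$ by \eqref{rigid}. Again one of them satisfies $H_i\le R_{2p}$. In both cases
\[
\min_{|i|\le n}H_i\le e^{-1.9p}<4^{-p}.
\]

By stationarity, with probability at least $1-Ce^{-cp}$ there is thus an $i\in[0,2n]$ with $H_i<4^{-p}$. Let $k_m$ be the last record not exceeding $i$. Then $u_{k_m}=\max_{0\le l\le i}u_l$, so \eqref{rigid} gives $\omega(u_{k_m})\le H_i$. On $\Gamma_p$ this is less than $R_{p+1}$, and hence $J_m\ge p$.
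\end{proof}

Fix $K=880C_1$ and $a=1/(2\sqrt K)$. The set of \textit{symmetric positions} among the first $N$ iterates is
\[
Z_N=\bigl\{t\in[0,1):\text{for some }0\le k<N,\ \beta^k_t=0\text{ and }|\beta^i_t|\ge a\sqrt{1-t}\text{ for all }0\le i<k\bigr\}.
\]
It is adapted to $(\mathcal F_t)$ and closed in $[0,1)$.

\begin{theorem}\label{symmetric}
Let $p\geq1$ be an integer and $N\ge2^{886p}$. With probability at least $1-Ce^{-cp}$ the set $Z_N$ contains points $v_1<\dots<v_r$ with $r\ge p/220$ and
\begin{equation}\label{spread}
a\sqrt{1-v_i}\le\omega(v_i)<1\quad(i\le r),\qquad\omega(v_i)>2\,\omega(v_{i+1})\quad(i<r).
\end{equation}
\end{theorem}
\begin{proof}
We may assume that $p$ is large. Work on $\Gamma_p$, take $m$ from Lemma \ref{time} and put $j=J_m\ge p$. By \eqref{density} at least $j/110$ of the records $k_1,\dots,k_m$ are protected. Their heights $H_k$ lie in $[4^{-j},p]$, and by Lemma \ref{records}(2) each is more than twice the next. At most $1+\log_2p$ of the heights are $\ge1$. The others lie in distinct intervals $[2^{-l-1},2^{-l})$ with $0\le l\le2j$. By Lemma \ref{range}(2), at most $2C_1j/K=j/440$ of these $l$ satisfy $\theta(2^{-l})>K4^{-l}$. After discarding both kinds of records we are left with at least
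\[
\frac j{110}-\frac j{440}-1-\log_2p\ge\frac p{220}
\]
protected records $k$. Each has $\omega(u_k)=H_k<2^{-l}$, and therefore
\[
1-u_k\le\theta(2^{-l})\le K4^{-l}\le4KH_k^2 .
\]
This says that $H_k\ge a\sqrt{1-u_k}$. By Lemma \ref{records}(2), $u_k\in Z_N$.
\end{proof}

\section{Exactness and Rate of Convergence: Coupling Approach}
We can now prove the main result.

\begin{theorem}\label{main}
The L\'evy transformation of Wiener space on $[0,\infty)$ has the following properties.
\begin{enumerate}
\item It is exact. In particular it is mixing and ergodic.
\item There are $c,C,\kappa>0$ such that $c/n\le\Delta(n)\le Cn^{-\kappa}$ for all $n\ge1$.
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section. We couple two Brownian motions that agree up to a time $s<1$, in such a way that their $N$-th iterates coincide on $[0,1]$ while their signs $h_N(1)$ are opposite.

\subsection{Auxiliary results}
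The first statement says that $T$ merges two copies which are mirrored at a symmetric position. This observation is due to Prokaj \cite{P1}. Its role is that of the coupling of symmetric points in \cite{KW}. For a stopping time $\tau$, let $B^\tau$ equal $B$ up to time $\tau$ and $2B_\tau-B$ afterwards. It is a BM by the reflection principle.

\begin{proposition}\label{mirror}
Let $\tau$ be a stopping time. Almost surely on the event
\[
\Bigl\{\tau\in Z_N,\ \max_{\tau\le t\le1}|B_t-B_\tau|<a\sqrt{1-\tau}\Bigr\}
\]
we have $T^NB^\tau=T^NB$ on $[0,1]$, and $h_N(1)$ takes opposite values for $B^\tau$ and $B$.
\end{proposition}
\begin{proof}
Take $k<N$ as in the definition of $Z_N$ and write $\tilde\beta^i=T^iB^\tau$. We claim that for $i\le k$ the paths $\beta^i$ and $\tilde\beta^i$ agree on $[0,\tau]$, and that for $t\in[\tau,1]$
\[
\beta^i_t=\beta^i_\tau+h_i(\tau)(B_t-B_\tau),\qquad\tilde\beta^i_t=\beta^i_\tau-h_i(\tau)(B_t-B_\tau).
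\]
This is clear for $i=0$. If it holds for some $i<k$, then both paths keep the sign of $\beta^i_\tau$ on $[\tau,1]$, and \eqref{levy} gives the claim for $i+1$. Since $\beta^k_\tau=0$, we get $\tilde\beta^k=-\beta^k$ on $[\tau,1]$. Thus $|\tilde\beta^k|=|\beta^k|$ on $[0,1]$, and by (L1) all later iterates coincide there. Exactly one factor of $h_N(1)$ has changed, namely the one with index $k$.
\end{proof}

The second statement reduces the problem to the signs $h_N$, in the spirit of \cite{P1,P2}.

\begin{proposition}\label{projection}
Let $f$ be predictable with $\EE\int_0^\infty f_t^2\,dt<\infty$. Then
\[
\Bigl\|\EE\Bigl[\int_0^\infty f_t\,dB_t\Bigm|\beta^N\Bigr]\Bigr\|_2^2\le\int_0^\infty\bigl\|\EE\bigl[f_th_N(t)\mid\beta^N_r,\,r\le t\bigr]\bigr\|_2^2\,dt .
\]
\end{proposition}
\begin{proof}
Every centered square integrable functional of $\beta^N$ has the form $G=\int g\,d\beta^N=\int gh_N\,dB$, where $g$ is predictable for the filtration of $\beta^N$. By the It\^o isometry, $\EE[G\int f\,dB]=\int\EE[g_tf_th_N(t)]\,dt$ and $\|G\|_2^2=\int\EE g_t^2\,dt$. Condition on $(\beta^N_r)_{r\le t}$, apply the Cauchy--Schwarz inequality and take the supremum over $\|G\|_2\le1$.
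\end{proof}

\subsection{Construction of the coupling}
Fix $s\in[0,1)$ and $N\ge1$, and put $\rho_0=s$. For $i=1,2,\dots$ the $i$-th round has two stages.
\begin{enumerate}
\item[a)] The copies move synchronously until the next symmetric position
\[
\tau_i=\inf\{t\ge\rho_{i-1}:t\in Z_N\}\wedge1 .
\]
If $\tau_i=1$, the construction ends without success, and we put $\rho_l=\tau_l=1$ for all $l\geq i$.
\item[b)] Otherwise we follow $B$ until the exit time
\[
\rho_i=\inf\bigl\{t\ge\tau_i:|B_t-B_{\tau_i}|=a\sqrt{1-\tau_i}\bigr\}\wedge1 .
\]
\textbf{First case:} $\rho_i=1$. The round is successful, and the second copy is the mirror image of $B$ from time $\tau_i$ on.\\
\textbf{Second case:} $\rho_i<1$. The second copy equals $B$ on $[\tau_i,\rho_i]$, and the next round begins.
\end{enumerate}
The events $S_i=\{\tau_i<1=\rho_i\}$ are disjoint. Let $S$ be their union. The second copy is $B'=B^{\tau_i}$ on $S_i$ and $B'=B$ on $S^c$.

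This coupling looks into the future of $B$, but $B'$ is still a BM. Indeed, reflection at $\tau_i$ preserves Wiener measure and changes neither $\tau_i$ nor $\rho_i$. Hence $\EE[G(B^{\tau_i});S_i]=\EE[G(B);S_i]$ for every bounded $G$, and we sum over $i$. Clearly $B'=B$ on $[0,s]$. An exit exactly at time $1$ has probability zero, so Proposition \ref{mirror} shows that a.s.\ on $S$
\begin{equation}\label{success}
T^NB'=T^NB\ \text{ on }[0,1],\qquad h_N'(1)=-h_N(1),
\end{equation}
where $h_N'$ is computed from $B'$.

\subsection{Analysis of the construction}
Every round that reaches stage b) succeeds with the same positive probability. It remains to see that an unsuccessful round uses up only a few of the points supplied by Theorem \ref{symmetric}.

\begin{proposition}\label{tail}
There is $\gamma>0$ such that $\PP(S^c)\le CN^{-\gamma}/(1-s)$ for all $N\geq1$ and $s\in[0,1)$.
\end{proposition}
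\begin{proof}
On $\{\rho_i<1\}$ put
\[
X_i=3+\frac12\log_2\frac{1-\tau_i}{1-\rho_i}.
\]
Let $\xi$ be the exit time of a standard BM from $(-a,a)$. On $\{\tau_i<1\}$ and given $\mathcal F_{\tau_i}$, the ratio $(\rho_i-\tau_i)/(1-\tau_i)$ has the law of $\xi\wedge1$. Since $\xi$ has a bounded density and $\PP(\xi<1)<1$, there is $\delta\in(0,1]$ with
\[
q:=\EE\bigl[\exp\bigl(3\delta-\tfrac\delta2\log_2(1-\xi)\bigr);\,\xi<1\bigr]<1 .
\]
The strong Markov property gives $\EE[e^{\delta(X_1+\dots+X_n)};\rho_n<1]\le q^n$. Hence the number $\nu$ of indices $i\geq1$ with $\rho_i<1$ is a.s.\ finite, and
\begin{equation}\label{moment}
\EE\, e^{\delta(X_1+\dots+X_\nu)}\le(1-q)^{-1}.
\end{equation}

We may assume that $p=\lfloor\frac1{886}\log_2N\rfloor\ge1$. Suppose that $S$ does not occur and that there are points $v_1<\dots<v_r$ as in Theorem \ref{symmetric}. By construction, each of them lies in $[0,s)$ or in one of the intervals $[\tau_i,\rho_i]$ with $i\le\nu$. By \eqref{spread}, at most $1-\log_2(a\sqrt{1-s})$ of them lie in $[0,s)$. Suppose that $y_1<\dots<y_b$ are those in $[\tau_i,\rho_i]$, with $b\ge2$. By \eqref{spread},
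\[
\omega(y_2)<\omega(y_1)-\omega(y_2)\le\max_{[y_1,y_2]}B-\min_{[y_1,y_2]}B\le2a\sqrt{1-\tau_i},
\]
and also $\omega(y_2)\ge2^{b-2}\omega(y_b)\ge2^{b-2}a\sqrt{1-\rho_i}$. Hence $b\le X_i$, which is trivially true for $b\le1$ as well. Altogether
\[
X_1+\dots+X_\nu\ge\frac p{220}-1+\log_2\bigl(a\sqrt{1-s}\bigr).
\]
Theorem \ref{symmetric}, \eqref{moment} and Markov's inequality now give
\[
\PP(S^c)\le Ce^{-cp}+Ce^{-\delta p/220}(1-s)^{-\delta/(2\log2)}.
\]
Since $\delta<2\log2$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\varphi$ be $\mathcal F_s$-measurable and let $G$ be a functional on $C[0,1]$, both bounded by $1$. The variable $\varphi\,h_N(1)\,G(\beta^N)$ has the same expectation whether it is computed from $B$ or from $B'$. By \eqref{success} the two values cancel on $S$, so this expectation is at most $\PP(S^c)$. Choose $G(\beta^N)=\EE[\varphi h_N(1)\mid\beta^N_r,\,r\le1]$ and apply Proposition \ref{tail}. After scaling we obtain, for all $0\le s<t$ and all $\mathcal F_s$-measurable $\varphi$ with $|\varphi|\le1$,
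\begin{equation}\label{signs}
\bigl\|\EE\bigl[\varphi\,h_N(t)\mid\beta^N_r,\,r\le t\bigr]\bigr\|_2^2\le\min\Bigl(1,\ CN^{-\gamma}\frac t{t-s}\Bigr).
\end{equation}

(1) Let $F=\varphi\,(B_{s'}-B_s)$ with $s<s'$ and $\varphi$ as above. Proposition \ref{projection}, \eqref{signs} and dominated convergence show that $\EE[F\mid\beta^N]\to0$ in $L^2$. By the It\^o representation theorem, such variables span a dense subspace of the centered square integrable functionals. Conditional expectations are contractions, so $\EE[F\mid\beta^N]\to\EE F$ for every $F\in L^2$.

(2) The lower bound is Proposition \ref{slow}. For the upper bound let $F$ be $1$-Lipschitz on $C[0,1]$. Let $F_m$ be its value at the piecewise linear interpolation of $B$ with mesh $1/m$. Summing fourth moments over the $m$ cells gives $\|F-F_m\|_2\le Cm^{-1/4}$.

The variable $F_m$ is a function $\Phi$ of the $m$ increments, and $\Phi$ is $1$-Lipschitz in each argument. By the Clark--Ocone formula, $F_m=\EE F_m+\int_0^1f_t\,dB_t$ with $f_t=\EE[\partial_i\Phi\mid\mathcal F_t]$ for $t\in[\frac{i-1}m,\frac im)$. Thus $f$ is a martingale bounded by $1$ on each cell. Put $\tilde f_t=f_{\lfloor m^2t\rfloor/m^2}$. Orthogonality of martingale increments gives
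\[
\EE\int_0^1(f_t-\tilde f_t)^2\,dt\le m\cdot m^{-2}=m^{-1}.
\]
By Proposition \ref{projection}, \eqref{signs} and the inequality $\min(1,x)\le\sqrt x$,
\[
\Bigl\|\EE\Bigl[\int_0^1\tilde f_t\,dB_t\Bigm|\beta^N\Bigr]\Bigr\|_2^2\le m^2\int_0^{m^{-2}}\Bigl(\frac{CN^{-\gamma}}{x}\Bigr)^{1/2}dx\le CmN^{-\gamma/2}.
\]
Hence $\Delta(N)\le C(m^{-1/4}+m^{1/2}N^{-\gamma/4})$. The choice $m=\lceil N^{\gamma/4}\rceil$ gives the claim with $\kappa=\gamma/16$.
\end{proof}

\section{Continuous martingales}
We close with the conjecture of Dubins, \'Emery and Yor. Its deduction from ergodicity is due to them \cite{DEY}. With mixing available it takes only a few lines.

\begin{corollary}\label{ocone}
Let $M$ be a continuous local martingale with $M_0=0$ and $\langle M\rangle_\infty=\infty$, and write $M=W_{\langle M\rangle}$ with a BM $W$. If $\int\sgn(M)\,dM$ has the same law as $M$, then $W$ and $\langle M\rangle$ are independent, that is, $M$ is an Ocone martingale.
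\end{corollary}
\begin{proof}
The local martingale $\int\sgn(M)\,dM=(TW)_{\langle M\rangle}$ has bracket $\langle M\rangle$. The bracket and the time-changed BM are measurable functions of the path, so $(TW,\langle M\rangle)$ has the law of $(W,\langle M\rangle)$. By iteration, so does $(T^nW,\langle M\rangle)$. Let $F,G$ be bounded and put $g(W)=\EE[G(\langle M\rangle)\mid W]$. Theorem \ref{main} gives
\[
\EE\bigl[F(W)G(\langle M\rangle)\bigr]=\EE\bigl[F(T^nW)g(W)\bigr]\longrightarrow\EE F(W)\,\EE G(\langle M\rangle).\qedhere
\]
\end{proof}

We have not tried to optimize the constants, and the exponent $\kappa$ produced by the proof is very small. Proposition \ref{slow} shows that it cannot exceed $1$. Our argument also does not decide whether the Bernoulli property of the discrete model in \cite{DS} carries over to BM.

\medskip
\noindent\textbf{Open Problem:} Determine the exact order of $\Delta(n)$, and decide whether the natural extension of $T$ is a Bernoulli shift.

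\end{document}
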